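\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Ionization of moving potential wells]{Absence of bound states and complete ionization for potential wells in non-periodic motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We study the Schr\"odinger equation in dimension $d\geq 2$ with a bounded potential supported in a fixed ball. We prove that every nonzero solution radiates if, during a single time interval, the potential is a well moving along a non-constant meromorphic path. Nothing more is required at other times. As a consequence, compactly supported wells are completely ionized by a large class of non-periodic dipole fields, of any strength and polarization.
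\end{abstract}

\section{Introduction}

\subsection{The Schr\"odinger equation with a moving well}

This paper concerns the equation
\begin{equation}\label{LS}\tag{LS}
i\partial_t u+\Delta u=W(x,t)u,\qquad (x,t)\in\R^d\times\R,\quad d\geq 2 .
\end{equation}
The main example is that of a moving well,
\begin{equation}\label{well}
W(x,t)=V(x-a(t)),
\end{equation}
where $V\in L^\infty(\R^d,\R)$ has compact support and $a:\R\to\R^d$ is continuous and bounded. The flow is then unitary on $L^2$.

A moving well also describes an atom in an electric field. Indeed, if $a\in C^2$, then
\[
\psi(x,t)=e^{-\frac i2\dot a(t)\cdot x}\,u(x+a(t),t)
\]
solves
\begin{equation}\label{dipole}
i\partial_t\psi+\Delta\psi=\Big(V(x)+\tfrac12\ddot a(t)\cdot x-\tfrac14\dot a(t)\cdot\dot a(t)\Big)\psi .
\end{equation}
This is the Kramers--Henneberger transformation. The last term can be removed by a phase, and \eqref{dipole} is the dipole model for the field $\mathcal E=\ddot a/2$.

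\subsection{The ionization problem}

At rest, the well can carry any finite number of bound states. One says that there is \emph{complete ionization} if none of them survives the motion, that is, if all $L^2$ solutions satisfy
\begin{equation}\label{ionization}
\lim_{t\to+\infty}\|u(t)\|_{L^2(B_r)}=0\qquad\text{for all }r>0,
\end{equation}
where $B_r=\{|x|<r\}$. The problem is to decide this when the forcing is neither small nor generic.

For periodic forcing, the obstruction is an eigenvalue of the Floquet operator, necessarily embedded in its continuous spectrum. Spectral and scattering theory are well developed \cite{MollerSkibsted,Skibsted}, and decay estimates hold away from such eigenvalues, or assuming that they are absent \cite{GJY,Goldberg}. They can exist for special forcings \cite{CCLR}. They were excluded at all amplitudes for a class of radial, compactly supported, monochromatic forcings in \cite{CLT}. For dipole fields, the weak field regime is studied in \cite{Yajima}. The work closest to ours is that of Costin, Lebowitz and Stucchio \cite{CLS}. They prove \eqref{ionization} in dimension one, for a Dirac mass $V$ and a periodic field with finitely many harmonics, and they point out the lack of such results for more realistic potentials.

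Without periodicity, there is no Floquet operator. For two incommensurate frequencies one can use the quasi-energy operator of \cite{JauslinLebowitz}, but its thresholds are dense in $\R$. Decay has been obtained for small perturbations under a Fermi golden rule \cite{SofferWeinstein,KirrWeinstein}, and for Markovian or Brownian motions, almost surely or on average \cite{Pillet,BSrandom}. For a finite pulse, lower bounds on the ionization probability are known when the momentum transfer is large enough \cite{FKS}. In the other direction, ionization is incomplete if $a$ is small in $\dot H^{1/2}\cap C$, see \cite{BSrough}. We are not aware of a result for deterministic, non-periodic dipole fields of arbitrary strength.

\subsection{Main results}

Let $I$ be an open interval. A map $a:I\to\R^d$ is called an \emph{arc} if
\begin{equation}\label{A}\tag{A}
\parbox{0.84\textwidth}{$a$ extends holomorphically to a connected open set $\Omega\subset\C$ with $\Omega\cap\R=I$, and the extension is unbounded on $\Omega\cap\{\Im t>0\}$.}
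\end{equation}
By Schwarz reflection and Liouville's theorem, this holds whenever $a$ is the restriction of a non-constant meromorphic map on $\C$. Polynomials, trigonometric sums and Gaussian pulses are examples, however short $I$ is. A path \emph{contains an arc} if its restriction to some interval is an arc.

We write $(f,g)=\int fg\dd x$ and $\mathcal D=\{\varphi:\ \widehat\varphi\in C_c^\infty(\R^d\setminus\{0\})\}$. A distributional solution of \eqref{LS} is \emph{non-radiating} if $u\in L^\infty(\R,L^2+L^q)$ for some $2\leq q<\infty$, and
\begin{equation}\label{nonrad}
\lim_{t\to\pm\infty}(u(t),e^{-it\Delta}\varphi)=0\qquad\text{for all }\varphi\in\mathcal D .
\end{equation}
This includes every solution whose orbit is precompact in $L^2$. The space $L^q$ leaves room for threshold resonances.

\begin{thm}\label{main}
Let $d\geq2$, and let $W\in L^\infty(\R^d\times\R)$ vanish for $x$ outside a fixed ball. Assume that $W(x,t)=V(x-a(t))$ for $t$ in some interval $I$, where $V\in L^\infty$ has compact support and $a:I\to\R^d$ is an arc. Then the only non-radiating solution of \eqref{LS} is $u=0$.
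\end{thm}

To deduce \eqref{ionization}, we must ask that the well never comes to rest. We assume that
\begin{equation}\label{P}\tag{P}
\parbox{0.84\textwidth}{every real sequence $(t_n)$ has a subsequence along which $a(t_n+\cdot)$ converges locally uniformly to a path containing an arc.}
\end{equation}

\begin{thm}\label{ion}
Let $d\geq2$, and let $W$ be given by \eqref{well}, where $a$ satisfies \eqref{P}. Then \eqref{ionization} holds for all $u(0)\in L^2$.
\end{thm}

\begin{thm}\label{scat}
If moreover $d\geq3$, then all solutions satisfy
\begin{align*}
\|u(t)\|_{L^2+L^\infty}&\leq C\langle t\rangle^{-d/2}\|u(0)\|_{L^1\cap L^2}\qquad(t\geq0),\\
\|u\|_{L^2(\R_+,L^{2d/(d-2)})}&\leq C\|u(0)\|_{L^2}.
\end{align*}
The limit $u_+=\lim_{t\to+\infty}e^{-it\Delta}u(t)$ exists in $L^2$, and $u(0)\mapsto u_+$ is unitary.
\end{thm}

There is no assumption of size, symmetry or smoothness on $V$, and none on the spectrum of $-\Delta+V$. The proof does use the compact support of $V$ and the condition $d\geq2$. We do not treat the Coulomb potential, nor paths which contain no arc.

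The proof of Theorem \ref{main} goes from spatial infinity towards the well. Far away, a non-radiating solution only has negative energies, so it is holomorphic for $\Im t>0$. A Carleman estimate carries this property into the well, in the moving frame. At a complex time where $|a|$ is large, the exterior solution is then generated by two sources which are far apart, and this forces it to vanish.

The idea of continuing a bound state to complex times and concluding by a Phragm\'en--Lindel\"of argument comes from \cite{CLS}, where the solution is explicit on each side of the Dirac mass. The incompatibility of two distant sources is the principle behind the scattering support of \cite{KusiakSylvester}. We test it on exponentials with a complex null vector, as in \cite{SylvesterUhlmann}.

\subsection{Implications for atoms in electric fields}

Condition \eqref{P} holds in each of the following cases.
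\begin{enumerate}
\item The path is a non-constant finite sum $\sum a_j\cos(\omega_jt+\theta_j)$ with $a_j\in\R^d$ and arbitrary real frequencies. No Diophantine condition is needed.
\item The path is bounded, its Fourier transform has compact support, and for some $T$ its oscillation on $[t,t+T]$ is bounded below uniformly in $t$. Indeed, its translates form a normal family of entire functions, and no limit is constant.
\item The path is obtained by running through finitely many closed loops, each containing an arc, in an arbitrary order. This covers square wave fields, and every realization of a random train of such pulses.
\end{enumerate}

Consider next a non-constant trigonometric polynomial $\mathfrak a:\mathbb T^n\to\R^d$ and rationally independent frequencies $\omega\in\R^n$. The quasi-energy operator is
\[
\mathcal K=-i\omega\cdot\partial_\theta-\Delta+V(x-\mathfrak a(\theta))\qquad\text{on }L^2(\mathbb T^n\times\R^d).
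\]
The group $e^{-it\mathcal K}$ acts by the flow of \eqref{LS} for the path $\mathfrak a(\theta+\omega t)$, followed by a translation in $\theta$. We apply our results for each $\theta$ and use dominated convergence. Theorem \ref{ion} shows that $\mathcal K$ has no eigenvalue. If $d\geq3$, Theorem \ref{scat} shows that $\mathcal K$ is unitarily equivalent to $-i\omega\cdot\partial_\theta-\Delta$, so its spectrum is purely absolutely continuous.

Finally, suppose that $a$ contains an arc and is constant on $(-\infty,-T]$ and on $[T,+\infty)$. If a solution were a superposition of bound states at both times $\pm T$, its orbit would be precompact, and it would vanish by Theorem \ref{main}. Such a pulse therefore ionizes every bound state with positive probability. In particular, no non-constant piecewise polynomial motion of the well transports a bound state without loss.

\section{Proof of Theorem \ref{main}}

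Let $u$ be non-radiating. We fix $\rho$ such that $W=0$ for $|x|\geq\rho$ and $\operatorname{supp}V\subset B_{\rho-1}$, and we set
\[
S=Wu\in L^\infty(\R,L^2(B_\rho)).
\]
By the equation, $u$ is weakly continuous in time with values in $L^2_{loc}$. If $h$ is $C^1$ in time with values in the Schwartz class $\mathcal S$, then
\begin{equation}\label{green}
\frac{\dd}{\dd t}(u,h)=i\big(u,(-i\partial_t+\Delta)h\big)-i(S,h).
\end{equation}
For a function $F$ of $\tau\in\R$, we write $\check F(t)=\int e^{i\tau t}F(\tau)\dd\tau$. The dot product on $\C^d$ is bilinear.

\subsection{Behavior of solutions outside the well}

Let $J$ be $(0,+\infty)$ or $(-\infty,0)$. We say that $S$ is \emph{silent on $J$} if
\begin{equation}\label{silent}
\int_\R(S,\check F)\dd t=0
\end{equation}
for all $F\in H_0^1(J,L^2(B_\rho))$ such that $(\Delta+\tau)F(\tau)=0$ in $B_\rho$ for each $\tau$. The left hand side is continuous for the $H^1$ norm, since $\|\check F\|_{L^1_tL^2_x}\lesssim\|F\|_{H^1_\tau L^2_x}$.

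\begin{lem}\label{herglotz}
For $S$ to be silent on $J$, it suffices that \eqref{silent} holds for
\begin{equation}\label{separated}
F(\tau,x)=f(\tau)\int_{\mathbb S^{d-1}}e^{i\sqrt\tau\,e\cdot x}P(e)\dd e,
\end{equation}
where $f\in C_c^\infty(J)$ and $P$ is a spherical harmonic. Moreover, $S$ is silent on $(0,+\infty)$.
\end{lem}

\begin{proof}
Multiplying a general $F$ by cutoffs in $\tau$, we can assume that it has compact support in $J$. Its expansion in spherical harmonics converges in $H^1(J,L^2(B_\rho))$, and each term solves the Helmholtz equation. The regular solutions of this equation with angular part $P$ form a line. By the Funk--Hecke formula, this line is spanned by the integral in \eqref{separated} when $\tau\neq0$. Each term is thus of the form \eqref{separated} with $f\in H^1$ compactly supported in $J$, and it remains to mollify $f$.

If $J=(0,+\infty)$, then \eqref{separated} gives $\check F=e^{-it\Delta}\varphi$ for some $\varphi\in\mathcal D$. In this case \eqref{silent} follows from \eqref{green} and \eqref{nonrad}.
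\end{proof}

\begin{lem}\label{spectrum}
If $S$ is silent on $J$, then $\int\check f(t)u(x,t)\dd t=0$ in $\{|x|>\rho\}$ for all $f\in C_c^\infty(J)$.
\end{lem}

\begin{proof}
Take $\varphi\in C_c^\infty(\{|x|>\rho\})$ and define
\[
h(t)=-i\int_0^{\infty}\check f(t+s)\,e^{is\Delta}\varphi\dd s,\qquad\text{so that}\qquad(-i\partial_t+\Delta)h=\check f\varphi .
\]
The Schwartz seminorms of $e^{is\Delta}\varphi$ grow polynomially in $s$. Hence $h(t)$ tends rapidly to $0$ in $\mathcal S$ as $t\to+\infty$. The same holds for $h(t)-e^{-it\Delta}h_-$ as $t\to-\infty$, where
\[
\widehat{h_-}(k)=-2\pi i f(|k|^2)\widehat\varphi(k).
\]
Since $h_-\in\mathcal D$, we get from \eqref{green} and \eqref{nonrad} that
\[
\int\check f(t)(u,\varphi)\dd t=\int(S,h)\dd t .
\]
By non-stationary phase, $\|h(t)\|_{L^2(B_\rho)}$ decays rapidly in both time directions. Thus $h=\check F$ on $B_\rho$, with $F$ smooth in $\tau$. As $h$ is the convolution in time of $\check f$ with a bounded kernel, $F$ is supported in $\operatorname{supp}f$. As $\varphi=0$ on $B_\rho$, we have $(\Delta+\tau)F=0$ there. Therefore $\int(S,h)\dd t=0$.
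\end{proof}

\begin{lem}\label{exterior}
Let $r>0$ and $|x_0|>\rho+r$. Then $(y,t)\mapsto u(x_0+y,t)$ extends to a continuous function on
\[
\{y\in\C^d:\ |y|<r/8\}\times\{\Im t\geq0\},
\]
which is holomorphic in $y$, holomorphic in $t$ for $\Im t>0$, and bounded uniformly in $x_0$.
\end{lem}

\begin{proof}
By Lemmas \ref{herglotz} and \ref{spectrum}, the bounded function $t\mapsto u(t)\in L^2(B(x_0,r))$ only contains the modes $e^{i\tau t}$ with $\tau\geq0$. Its Poisson integral, still denoted by $u$, is therefore bounded and holomorphic in $\{\Im t>0\}$. It solves $i\partial_tu+\Delta u=0$. Consequently, for fixed $t$, the function $s\mapsto u(t-is)$ solves the heat equation on $B(x_0,r)\times(-\infty,0]$.

Let $p(x,s)=(4\pi s)^{-d/2}e^{-x\cdot x/4s}$. Let $\chi$ be a cutoff supported in $B(x_0,r)\times(-2,0]$ and equal to $1$ on $B(x_0,r/2)\times[-1,0]$. For $\Im t>0$ and $|x-x_0|<r/8$,
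\[
u(x,t)=\int_{-2}^0\!\int u(z,t-is)\,(\partial_s+\Delta_z)\big[\chi(z,s)p(x-z,-s)\big]\dd z\dd s .
\]
The integrand vanishes unless $s\leq-1$ or $|z-x_0|\geq r/2$. In the latter case,
\[
\Re\,(x-z)\cdot(x-z)\geq r^2/8
\]
for all complex $x$ with $|x-x_0|<r/8$. The kernel is thus bounded and holomorphic in $x$, and the formula defines the required extension. It is continuous up to $\Im t=0$ by dominated convergence, and it agrees there with $u$ by weak continuity.
\end{proof}

\subsection{Continuation to complex times inside the well}

Given $L,\lambda>0$, we set $y=x_1+L+1$ and $\|v\|_\lambda=\|e^{\lambda y^2/2}v\|_{L^2}$. We use the following classical Carleman estimate.

\begin{lem}\label{carleman}
If $v\in H^2(\R^d)$ is supported in $\overline{B_L}$ and $\tau\in\R$, then
\[
2\lambda^{3/2}\|v\|_\lambda\leq\|(\Delta+\tau)v\|_\lambda .
\]
\end{lem}

\begin{proof}
We have $e^{\lambda y^2/2}(\Delta+\tau)e^{-\lambda y^2/2}=M_1-M_2$, where $M_1=\Delta+\tau+\lambda^2y^2$ is symmetric and $M_2=2\lambda y\partial_1+\lambda$ is antisymmetric. Their commutator is $[M_1,M_2]=4\lambda\partial_1^2-4\lambda^3y^2$. For a test function $g$, this gives
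\[
\|(M_1-M_2)g\|_{L^2}^2\geq4\lambda\|\partial_1g\|_{L^2}^2+4\lambda^3\|yg\|_{L^2}^2 .
\]
We conclude by density, since $y\geq1$ on $\overline{B_L}$.
\end{proof}

Functions in $L^2(B_L)$ are extended by zero to $\R^d$. In the next lemma, it is essential that the equation holds on all of $\R^d$.

\begin{lem}[Continuation in time]\label{continuation}
Let $D\subset\C$ be a simply connected domain, and let $b:D\to L^\infty(B_L)$ and $G:D\to L^2(B_L)$ be holomorphic. Assume that $\psi$ is holomorphic near some point of $D$ with values in $L^2(B_L)$, and that
\[
(i\partial_t+\Delta)\psi=b\psi+G\qquad\text{in }\R^d .
\]
Then $\psi$ extends holomorphically to $D$.
\end{lem}

\begin{proof}
The equation is preserved by analytic continuation. By the monodromy theorem, it is enough to prove the following: if $\psi$ is holomorphic near $t_0$ and $\{|t-t_0|\leq r\}\subset D$, then the Taylor series of $\psi$ at $t_0$ has radius of convergence at least $r$.

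Denote the Taylor coefficients by $\psi_j$, $b_j$, $G_j$. We know that $\|\psi_j\|_{L^2}\leq Cr_0^{-j}$ for some $r_0\in(0,r]$, and that
\[
C_b=\sum_j r^j\|b_j\|_{L^\infty}<\infty,\qquad\sum_jr^j\|G_j\|_{L^2}<\infty .
\]
The equation reads
\[
\Delta\psi_j=-i(j+1)\psi_{j+1}+\sum_{l\leq j}b_l\psi_{j-l}+G_j ,
\]
and in particular $\psi_j\in H^2(\R^d)$. We fix $n\geq1$ and introduce the weights
\[
\mu_j=r^j\quad(j\leq n),\qquad\mu_j=r^n\delta^{j-n}\quad(j>n),\qquad\text{where }\delta=r_0^2/r\leq r .
\]
They satisfy $\mu_j\leq r^l\mu_{j-l}$, $\mu_j\leq\delta^{-1}\mu_{j+1}$ and $\mu_{2n}=r_0^{2n}$. Let $\Sigma=\sum_{j\leq2n}\mu_j\|\psi_j\|_\lambda$. We apply Lemma \ref{carleman} to each $\psi_j$ and sum, to obtain
\begin{align*}
2\lambda^{3/2}\Sigma&\leq\Big(\frac{2n}\delta+C_b\Big)\Sigma+(2n+1)\mu_{2n}\|\psi_{2n+1}\|_\lambda+\sum_jr^j\|G_j\|_\lambda\\
&\leq\Big(\frac{2n}\delta+C_b\Big)\Sigma+Cn\,e^{C\lambda},
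\end{align*}
with $C$ independent of $n$ and $\lambda$. The choice $\lambda^{3/2}=2n/\delta+C_b$ yields
\[
r^n\|\psi_n\|_{L^2}\leq\Sigma\leq Ce^{Cn^{2/3}},
\]
which proves the claim.
\end{proof}

By \eqref{A}, we can fix $t_*\in\Omega$ with
\[
\Im t_*>0,\qquad|a(t_*)|>2\rho .
\]
There is a polygonal path in $\Omega$ which starts on $I$, then stays in the upper half-plane, and ends at $t_*$. Thickening it, we obtain a Jordan domain $D^+\ni t_*$ whose closure lies in $\Omega$. It is bounded by a segment $[\alpha,\beta]\subset I$ and by a piecewise smooth curve $\Gamma$ going from $\alpha$ to $\beta$ in the upper half-plane. For $t\in I$, we set
\[
U(x,t)=u(x+a(t),t).
\]

\begin{lem}\label{profile}
The function $U:(\alpha,\beta)\to L^2(B_\rho)$ is the boundary value of a holomorphic function $D^+\to L^2(B_\rho)$. The latter is locally of Hardy class $H^2$ along $(\alpha,\beta)$, so that Cauchy's theorem applies to contours ending transversally on this interval.
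\end{lem}

\begin{proof}
Let $A=\max_{\overline{D^+}}|a|$ and $L=\rho+8A+3$. Let $\eta\in C_c^\infty(B_L)$ be equal to $1$ on $B_{L-1}$. By \eqref{dipole}, the function $\psi=\eta e^{-\frac i2\dot a\cdot x}U$ solves
\[
(i\partial_t+\Delta)\psi=b\psi+G\qquad\text{on }\R^d\times I,
\]
with
\[
b=V+\tfrac12\ddot a\cdot x-\tfrac14\dot a\cdot\dot a,\qquad G=[\Delta,\eta]\big(e^{-\frac i2\dot a\cdot x}U\big).
\]
The coefficient $b$ is holomorphic on $\Omega$. The source $G$ is supported in $\{|x|\geq L-1\}$. By Lemma \ref{exterior} with $r=8A+1$, it extends to a function which is continuous on $\overline{D^+}$ and holomorphic in $D^+$.

Let $D\subset\Omega$ be the union of $D^+$, of $(\alpha,\beta)$, and of a thin open rectangle below $(\alpha,\beta)$. We consider the Cauchy integral
\[
\Psi(z)=\frac1{2\pi i}\int_\alpha^\beta\frac{\psi(t)}{t-z}\dd t .
\]
For $z\in D$ with $\Im z<0$, we integrate by parts and move the integral of $G$ to $\Gamma$. This gives
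\begin{multline*}
2\pi i\,\big(i\partial_z+\Delta-b(z)\big)\Psi(z)=\int_\alpha^\beta\frac{b(t)-b(z)}{t-z}\psi(t)\dd t\\
+\int_\Gamma\frac{G(t)}{t-z}\dd t-\frac{i\psi(\beta)}{\beta-z}+\frac{i\psi(\alpha)}{\alpha-z}.
\end{multline*}
The right hand side is holomorphic on the whole of $D$, with values in $L^2(B_L)$. By Lemma \ref{continuation}, the restriction of $\Psi$ to $D\cap\{\Im z<0\}$ extends to a holomorphic function $\Psi^-$ on $D$.

In the upper half-plane, $\Psi$ belongs to the Hardy space $H^2$. By the Plemelj formula, the function $\Psi-\Psi^-$ on $D^+$ has boundary value $\psi$. We finally multiply by $e^{\frac i2\dot a\cdot x}$ and restrict to $B_\rho$.
\end{proof}

\subsection{Orthogonality to exponential solutions}

Let $\mathcal N$ be the set of vectors $\nu=e+ie'$, where $e,e'\in\R^d$ are orthonormal. They satisfy $\nu\cdot\nu=0$, $\nu\cdot\bar\nu=2$, and $|\nu\cdot x|\leq|x|$ for real $x$. For $w\in\C\setminus\{0\}$, the function
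\[
E_{\nu,w}(\tau,x)=\exp\Big(w\,\nu\cdot x-\frac{\tau}{4w}\,\bar\nu\cdot x\Big)
\]
solves $(\Delta+\tau)E_{\nu,w}=0$. For $f\in C_c^\infty(\R)$, we have
\[
(fE_{\nu,w})^\vee(x,t)=e^{w\nu\cdot x}\,\check f\big(t+\sigma(x)\big),\qquad\text{where }\sigma(x)=\frac{i\,\bar\nu\cdot x}{4w}.
\]
If $e,e'$ span a plane containing $\Re a(t_*)$ and $\Im a(t_*)$, then
\[
|\nu\cdot a(t_*)|^2+|\bar\nu\cdot a(t_*)|^2=2|a(t_*)|^2 .
\]
We can therefore choose $\nu_0\in\mathcal N$ with $|\nu_0\cdot a(t_*)|>2\rho$.

\begin{lem}\label{orthogonality}
For all $\nu\in SO(d)\nu_0$, $w\neq0$ and $f\in C_c^\infty(\R)$,
\begin{equation}\label{orth}
\int_\R\big(S,(fE_{\nu,w})^\vee\big)\dd t=0 .
\end{equation}
\end{lem}

\begin{proof}
The left hand side is holomorphic in $w\neq0$ and real analytic on the connected group $SO(d)$. We can thus assume that $z_*=\nu\cdot a(t_*)$ satisfies $|z_*|>2\rho$, and that $|w|$ is large.

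\medskip

\noindent 1) \emph{The setting.} Take a curve in $D^+$ which meets $(\alpha,\beta)$ transversally at its endpoints $\alpha'<\beta'$, and which encloses with $[\alpha',\beta']$ a Jordan domain $D'\ni t_*$. Let $\Lambda$ be the real line with $[\alpha',\beta']$ replaced by this curve. Let $\gamma$ be a path from $-2i$ to $t_*$ which does not meet $\Lambda$.

We choose $\delta\in(0,1/4)$ such that $\operatorname{dist}(\gamma,\Lambda)>2\delta$, such that the disc $\{|t-t_*|\leq3\delta\}$ lies in $D'$, and such that $|\nu\cdot a(t)-z_*|\leq1$ on this disc. We then choose $w_0$ such that
\[
|\sigma(x)|\leq\delta,\qquad|\sigma(x+a(t))|\leq\delta\qquad\text{for }|w|\geq w_0,\ x\in B_\rho,\ t\in\overline{D^+}.
\]
Define
\[
\kappa_\zeta(z)=\frac1{z-\zeta}-\frac1{z+i},\qquad m(t)=\int e^{w\nu\cdot x}S(x,t)\,\kappa_\zeta\big(t+\sigma(x)\big)\dd x ,
\]
and $\Phi(w,\zeta)=\int_\R m(t)\dd t$. This function is holomorphic for $|w|>w_0$ and $|\Im\zeta|>\delta$. For fixed $\zeta$, it satisfies
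\begin{equation}\label{bound1}
|\Phi(w,\zeta)|\leq Ce^{\rho|w|}.
\end{equation}

\medskip

\noindent 2) \emph{The lower half-plane.} If $\Im\zeta<-\delta$, then $e^{w\nu\cdot x}\kappa_\zeta(t+\sigma(x))=\check F(x,t)$, where
\[
F(\tau)=-i\big(e^{-i\tau\zeta}-e^{-\tau}\big)E_{\nu,w}(\tau)\,\mathbf 1_{\tau>0}.
\]
This function vanishes at $\tau=0$, and decays exponentially together with its derivative. Since $S$ is silent on $(0,+\infty)$,
\begin{equation}\label{lower}
\Phi(w,\zeta)=0\qquad\text{for }\Im\zeta<-\delta .
\end{equation}

\medskip

\noindent 3) \emph{A second bound near $t_*$.} For $t\in I$, a change of variables gives
\[
m(t)=\int_{B_{\rho-1}}e^{w\nu\cdot(x+a(t))}V(x)U(x,t)\,\kappa_\zeta\big(t+\sigma(x+a(t))\big)\dd x .
\]
By Lemma \ref{profile}, this extends holomorphically to $\{t\in D^+:\ |t-\zeta|>\delta\}$. The function
\[
\Phi_\Lambda(w,\zeta)=\int_\Lambda m(t)\dd t
\]
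is holomorphic in $\zeta$ in the $\delta$-neighborhood of $\gamma$. Near $\zeta=-2i$, it equals $\Phi$ by Cauchy's theorem, and so it vanishes by \eqref{lower}. Hence $\Phi_\Lambda=0$ for $|\zeta-t_*|<\delta$. For such $\zeta$, a second use of Cauchy's theorem gives
\[
\Phi=\Phi-\Phi_\Lambda=\oint_{|t-t_*|=3\delta}m(t)\dd t .
\]
On this circle, $|\nu\cdot(x+a(t))-z_*|\leq\rho$ for $x\in B_{\rho-1}$. It follows that
\begin{equation}\label{bound2}
|\Phi(w,\zeta)|\leq Ce^{\Re(wz_*)+\rho|w|}.
\end{equation}

\medskip

\noindent 4) \emph{The upper half-plane.} Fix $|\zeta-t_*|<\delta$ and consider
\[
g(\xi)=e^{-|z_*|\xi/2}\,\Phi\big(\xi\bar z_*/|z_*|,\zeta\big),\qquad\Im\xi\geq w_0+1 .
\]
It is holomorphic and of exponential type. On the boundary line, we use \eqref{bound1} for $\Re\xi\geq0$ and \eqref{bound2} for $\Re\xi\leq0$, and we find
\[
|g(\xi)|\leq Ce^{-(|z_*|/2-\rho)|\Re\xi|}.
\]
Carlson's theorem \cite[\S5.8]{Titchmarsh} states that a holomorphic function of exponential type in a closed half-plane is zero if it decays exponentially along the boundary. Since $|z_*|>2\rho$, we get $g=0$. By analytic continuation, $\Phi(w,\zeta)=0$ for $|w|>w_0$ and $\Im\zeta>\delta$.

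\medskip

\noindent 5) \emph{Conclusion.} The function $\check f$ is entire and decays rapidly in horizontal strips. For $|\Im z|\leq\delta$, Cauchy's formula gives
\[
\check f(z)=\frac1{2\pi i}\Big(\int_{\Im\zeta=1}-\int_{\Im\zeta=-1}\Big)\check f(\zeta)\,\kappa_\zeta(z)\dd\zeta ,
\]
where the term $1/(z+i)$ does not contribute. The $L^1$ norm of $\kappa_\zeta$ on the lines $\Im z=c$, $|c|\leq\delta$, is $O(\langle\zeta\rangle)$, so Fubini's theorem applies. As $\Phi$ vanishes on both lines $\Im\zeta=\pm1$, we obtain \eqref{orth}.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

We first show that $S$ is silent on $(-\infty,0)$. Let $f\in C_c^\infty((-\infty,0))$ and $w(\tau)=\sqrt{|\tau|}/2$. For $\nu=e+ie'$, we have $E_{\nu,w(\tau)}(\tau,x)=e^{\sqrt{|\tau|}\,e\cdot x}$. Integrating over the boundary of an annulus centered at $0$ which contains $w(\operatorname{supp}f)$,
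\[
f(\tau)e^{\sqrt{|\tau|}\,e\cdot x}=\frac1{2\pi i}\oint\frac{f(\tau)}{w-w(\tau)}E_{\nu,w}(\tau,x)\dd w .
\]
By Lemma \ref{orthogonality}, the left hand side satisfies \eqref{silent}. Every unit vector $e$ is the real part of some $\nu\in SO(d)\nu_0$, so the claim follows from Lemma \ref{herglotz}.

By Lemma \ref{spectrum}, the Fourier transform in time of $u$ in $\{|x|>\rho\}$ is now supported at $\tau=0$. Since $u$ is bounded in time,
\[
u(x,t)=u_*(x)\qquad\text{for }|x|>\rho,
\]
and $u_*$ is harmonic.

Next, we check that \eqref{orth} holds for all $\nu\in\mathcal N$. If $d\geq3$, then $SO(d)\nu_0=\mathcal N$. If $d=2$, the orbit of $\bar\nu_0$ remains. We now know that $S$ is silent on $(-\infty,0)$. Since $u$ is static outside $B_\rho$, the conclusion of Lemma \ref{exterior} holds for $\Im t\leq0$ as well. Moreover, $a$ extends by Schwarz reflection, and $|\bar\nu_0\cdot a(\bar t_*)|>2\rho$. The proofs of Lemmas \ref{profile} and \ref{orthogonality} therefore apply with the two half-planes exchanged, and with $(\bar t_*,\bar\nu_0)$ in place of $(t_*,\nu_0)$. This gives the missing orbit.

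Let $\eta\in C_c^\infty(\R^d)$ be equal to $1$ near $\overline{B_\rho}$. We integrate \eqref{green} in time for $h=\eta\,(fE_{\nu,w})^\vee$ with $f(0)=1$. By \eqref{orth},
\[
\big(u_*,[\Delta,\eta]e^{w\nu\cdot x}\big)=0 .
\]
Equivalently, the test function $g=\Delta((1-\eta)u_*)$ satisfies $(g,e^{w\nu\cdot x})=0$ for all $w\neq0$ and $\nu\in\mathcal N$. The functions $(\nu\cdot x)^l$, $l\geq0$, span the harmonic polynomials, so all the multipole moments of $g$ vanish. Its Newton potential $N_g$, which solves $\Delta N_g=g$, thus has compact support. The function $(1-\eta)u_*-N_g$ is harmonic on $\R^d$ and belongs to $L^2+L^q$, so it is zero. Hence $u(t)$ is supported in a ball $\overline{B_L}$ independent of $t$.

Finally, $v=u/\cosh t$ belongs to $L^2(\R^d\times\R)$ and solves
\[
(i\partial_t+\Delta)v=(W-i\tanh t)v .
\]
We take the Fourier transform in time, apply Lemma \ref{carleman} for almost every $\tau$, and use Plancherel's theorem. We get
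\[
2\lambda^{3/2}\|e^{\lambda y^2/2}v\|_{L^2_{x,t}}\leq\big(\|W\|_{L^\infty}+1\big)\|e^{\lambda y^2/2}v\|_{L^2_{x,t}} .
\]
Taking $\lambda$ large shows that $u=0$. \qed

\section{Proof of Theorem \ref{ion}}

From now on, $W$ is given by \eqref{well} and $a$ satisfies \eqref{P}. We keep the notation $\rho$ and $S=Wu$. If $a(t_n+\cdot)\to a_\infty$ locally uniformly, then for each $t$ the multiplication operators $W(t_n+t)$ converge strongly on $L^2$ to $W_\infty(t)=V(\cdot-a_\infty(t))$.

\subsection{Weak convergence to zero}

Let $u$ be an $L^2$ solution. For $\varphi\in\mathcal D$, the norm $\|e^{-it\Delta}\varphi\|_{L^2(B_\rho)}$ is integrable in time. By \eqref{green} and the conservation of mass, $e^{-it\Delta}u(t)$ has weak limits $u_\pm\in L^2$ as $t\to\pm\infty$. For any $t_n$, they satisfy
\begin{equation}\label{weak}
(u(t_n),\varphi)=(u_\pm,e^{it_n\Delta}\varphi)+i\int_0^{\pm\infty}\big(S(t_n+t),e^{-it\Delta}\varphi\big)\dd t .
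\end{equation}

Let $t_n\to+\infty$. The functions $u(t_n+\cdot)$ are bounded in $L^2$ and equicontinuous in $H^{-2}$. Along a subsequence, $a(t_n+\cdot)$ converges to a path $a_\infty$ containing an arc, and $u(t_n+t)\rightharpoonup v(t)$ in $L^2$ for every $t$. The limit $v$ solves \eqref{LS} with the potential $W_\infty$. Since $e^{it_n\Delta}\varphi\rightharpoonup0$, dominated convergence in \eqref{weak} gives
\[
(v(0),\varphi)=i\int_0^{\pm\infty}\big(W_\infty v,e^{-it\Delta}\varphi\big)\dd t .
\]
By \eqref{green}, this says that $v$ is non-radiating, and $v=0$ by Theorem \ref{main}. The sequence $(t_n)$ was arbitrary, so $u(t)\rightharpoonup0$ as $t\to+\infty$.

\subsection{End of the proof of Theorem \ref{ion}}

Fix $r\geq\rho$. Let $P_{\leq N}$ be a smooth cutoff to frequencies $|k|\lesssim N$, and let $P_{>N}=1-P_{\leq N}$. For $N\geq1$,
\begin{equation}\label{high}
\|\mathbf 1_{B_r}P_{>N}e^{is\Delta}\mathbf 1_{B_r}\|_{L^2\to L^2}\leq C_r\langle Ns\rangle^{-2}.
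\end{equation}
This is clear if $N|s|\lesssim r$. Otherwise, by non-stationary phase, the dyadic piece of frequency $M\gtrsim N$ has a kernel which is $O(M^d(M^2|s|)^{-d-1})$ on $B_r\times B_r$, and we sum over $M$.

Duhamel's formula and \eqref{high} imply that, for $t\geq0$,
\[
\|u(t)\|_{L^2(B_r)}\leq\|P_{\leq N}u(t)\|_{L^2(B_r)}+\|e^{it\Delta}P_{>N}u(0)\|_{L^2(B_r)}+\frac CN\|u(0)\|_{L^2}.
\]
As $t\to+\infty$, the first term tends to $0$ because $\mathbf 1_{B_r}P_{\leq N}$ is compact. The second one tends to $0$ by local decay for the free flow. Letting $N\to\infty$ proves \eqref{ionization}. \qed

\section{Proof of Theorem \ref{scat}}

We use the method of limit operators \cite{RRS}, together with a localization argument in the manner of \cite{Sjostrand}. Strichartz estimates are deduced from local decay as in \cite{RodnianskiSchlag}.

Let $d\geq3$ and $\mathcal X=L^2(B_\rho)$. The operators $k(t)=\mathbf 1_{B_\rho}e^{it\Delta}\mathbf 1_{B_\rho}$ on $\mathcal X$ are compact and norm continuous for $t\neq0$, and $\|k(t)\|\leq C\langle t\rangle^{-d/2}$. For functions of time with values in $\mathcal X$, we define
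\[
K_+g(t)=\int_{-\infty}^tk(t-s)g(s)\dd s,\qquad K_-g(t)=\int_t^{+\infty}k(t-s)g(s)\dd s,
\]
and
\[
A_\pm f=f\pm iK_\pm(Wf),\qquad|f|_j=\|f\|_{L^2([j,j+1],\mathcal X)}\quad(j\in\mathbb Z).
\]

\subsection{Inversion results for $A_+$ and $A_-$}

\begin{lem}\label{limit}
If $\sup_j|f|_j<\infty$, then $\sup_j|f|_j\leq C\sup_j\big(|A_+f|_j+|A_-f|_j\big)$.
\end{lem}

\begin{proof}
If not, there are $f_n$ and $j_n$ with $\sup_j|f_n|_j=1$, $|f_n|_{j_n}\geq1/2$ and $\sup_j|A_\pm f_n|_j\to0$. We translate time by $j_n$ and denote by $W_n$ the translated potentials. Along a subsequence, the paths converge to a path containing an arc, and $f_n\rightharpoonup f$ in $L^2_{loc}(\R,\mathcal X)$. Then $W_nf_n\rightharpoonup g=W_\infty f$.

By the compactness and the decay of $k$, we have $K_\pm(W_nf_n)(t)\to K_\pm g(t)$ in $\mathcal X$ for each $t$, with a uniform bound. Hence $f_n\to f$ strongly in $L^2([0,1],\mathcal X)$, so that $f\neq0$. Furthermore, $f=\mp iK_\pm g\in L^\infty(\R,\mathcal X)$. Define
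\[
v_+(t)=-i\int_{-\infty}^te^{i(t-s)\Delta}g(s)\dd s,\qquad v_-(t)=i\int_t^{+\infty}e^{i(t-s)\Delta}g(s)\dd s .
\]
By the free dispersive estimate, $v_\pm\in L^\infty(\R,L^2+L^q)$ for $q>2d/(d-2)$. Both functions equal $f$ on $B_\rho$, so both solve \eqref{LS} with the potential $W_\infty$.

The difference $v_+-v_-$ solves the free equation and vanishes on $B_\rho\times\R$. For $\chi\in C_c^\infty(\R)$, the function $\int\check\chi\,(v_+-v_-)\dd t$ has a compactly supported Fourier transform in $x$. It is thus real analytic, and it vanishes on $B_\rho$, so it is zero. This shows that $v_+=v_-$.

The formula for $v_+$ gives \eqref{nonrad} at $-\infty$, and the formula for $v_-$ gives it at $+\infty$. By Theorem \ref{main}, $v_+=0$, which contradicts $f\neq0$.
\end{proof}

\begin{lem}\label{local}
Let $A$ be either $A_+$ or the pair $(A_+,A_-)$. Assume that, for some $p\in\{2,\infty\}$ and all $f\in L^2(\R,\mathcal X)$ with compact support,
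\[
\big\|(|f|_j)_j\big\|_{\ell^p}\leq C\big\|(|Af|_j)_j\big\|_{\ell^p}.
\]
Then every $f$ with $\sup_j|f|_j<\infty$ satisfies
\begin{equation}\label{conv}
|f|_j\leq C'\sum_l\langle j-l\rangle^{-d/2}|Af|_l .
\end{equation}
\end{lem}

\begin{proof}
Let $N$ be a large integer. Let $\theta_m(t)=\theta(t/N-m)$, where $0\leq\theta\leq1$ is smooth, equal to $1$ on $[0,1]$ and supported in $[-1,2]$. Denote by $F_m$ and $G_m$ the $\ell^p$ norms of $|f|_j$ and $|Af|_j$ over the block $mN\leq j<(m+1)N$. We apply the assumption to $\theta_mf$, and write $A\theta_mf=\theta_mAf+[A,\theta_m]f$.

The kernel of the commutator is bounded by $C\langle t-s\rangle^{-d/2}|\theta_m(t)-\theta_m(s)|$. By Schur's test, a block $m'$ with $|m-m'|\leq2$ contributes at most
\[
CF_{m'}\sum_j\langle j\rangle^{-d/2}\min\big(1,\langle j\rangle/N\big),
\]
and a block with $|m-m'|\geq3$ contributes at most $CN^{1-d/2}|m-m'|^{-d/2}F_{m'}$. Setting $\varpi_m=\langle m\rangle^{-d/2}$, we obtain
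\[
F\leq C\,\varpi*G+\varepsilon_N\,\varpi*F,
\]
where $\varepsilon_N\to0$ as $N\to\infty$. Since $d/2>1$, we have $\varpi*\varpi\leq C\varpi$. As $F$ is bounded, for $N$ large we can iterate the inequality and get $F\leq C\varpi*G$. With $N$ now fixed, this is \eqref{conv}.
\end{proof}

\begin{lem}[Inversion of $A_+$]\label{inversion}
The estimate \eqref{conv} holds for $A=A_+$.
\end{lem}

\begin{proof}
In this proof, norms and Hermitian products are those of $L^2(\R,\mathcal X)$ unless otherwise indicated. Let $f$ belong to this space. Lemma \ref{limit}, Lemma \ref{local} with $p=\infty$, and Young's inequality give
\begin{equation}\label{two}
\|f\|\leq C\big(\|A_+f\|+\|A_-f\|\big).
\end{equation}
Define $T\varphi(t)=\mathbf 1_{B_\rho}e^{it\Delta}\varphi$. Since $TT^*=K_++K_-$, the operator $T$ is bounded from $L^2(\R^d)$ to $L^2(\R,\mathcal X)$. Let $g=Wf$. As $W$ is real and $K_+^*=K_-$,
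\[
\Im\langle A_+f,g\rangle=\Re\langle K_+g,g\rangle=\tfrac12\|T^*g\|_{L^2(\R^d)}^2 .
\]
We also have $A_-f=A_+f-iTT^*g$. Therefore
\[
\|A_-f\|\leq\|A_+f\|+C\|A_+f\|^{1/2}\|f\|^{1/2}.
\]
Inserting this into \eqref{two} yields $\|f\|\leq C\|A_+f\|$. We conclude by Lemma \ref{local} with $p=2$.
\end{proof}

\subsection{End of the proof of Theorem \ref{scat}}

Let $f=\mathbf 1_{t>0}\mathbf 1_{B_\rho}u$. It is bounded in $\mathcal X$ by the conservation of mass, and Duhamel's formula reads $A_+f=\mathbf 1_{t>0}\,Tu(0)$. By Lemma \ref{inversion},
\[
\|f\|_{L^2(\R,\mathcal X)}\leq C\|u(0)\|_{L^2},\qquad|f|_j\leq C\langle j\rangle^{-d/2}\|u(0)\|_{L^1\cap L^2}.
\]
For $t\geq0$, we write
\[
u(t)=e^{it\Delta}u(0)-i\int_0^te^{i(t-s)\Delta}(Wf)(s)\dd s .
\]
The free flow maps $L^1\cap L^2$ to $L^2+L^\infty$ with norm $O(\langle t\rangle^{-d/2})$, so the second bound on $f$ gives the decay estimate.

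The first bound on $f$ controls $Wf$ in $L^2(\R,L^{2d/(d+2)})$. We then apply the endpoint estimate of Keel and Tao \cite{KeelTao}: for $d\geq3$,
\[
\|u\|_{L^2(\R_+,L^{2d/(d-2)})}\lesssim\|u(0)\|_{L^2}+\|(i\partial_t+\Delta)u\|_{L^2(\R_+,L^{2d/(d+2)})}.
\]

Since $T^*$ is bounded, $e^{-it\Delta}u(t)$ converges in $L^2$ to $u_+=u(0)-iT^*(Wf)$. The map $u(0)\mapsto u_+$ is an isometry by the conservation of mass. If $\varphi\in\mathcal D$, then $\|W(t)e^{it\Delta}\varphi\|_{L^2}$ is integrable in time, and Cook's method provides a solution with $u_+=\varphi$. The range of this isometry is therefore dense, and it is unitary. \qed

\begin{thebibliography}{99}

\bibitem{BSrough} M. Beceanu and A. Soffer. The Schr\"odinger equation with a potential in rough motion. \emph{Comm. Partial Differential Equations}, 37, 2012.

\bibitem{BSrandom} M. Beceanu and A. Soffer. The Schr\"odinger equation with potential in random motion. arXiv:1111.4584.

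\bibitem{CCLR} O. Costin, R. D. Costin, J. L. Lebowitz, and A. Rokhlenko. Evolution of a model quantum system under time periodic forcing: conditions for complete ionization. \emph{Comm. Math. Phys.}, 221, 2001.

\bibitem{CLS} O. Costin, J. L. Lebowitz, and C. Stucchio. Ionization in a 1-dimensional dipole model. \emph{Rev. Math. Phys.}, 20, 2008.

\bibitem{CLT} O. Costin, J. L. Lebowitz, and S. Tanveer. Ionization of Coulomb systems in $\R^3$ by time periodic forcings of arbitrary size. \emph{Comm. Math. Phys.}, 296, 2010.

\bibitem{FKS} A. Fring, V. Kostrykin, and R. Schrader. On the absence of bound-state stabilization through short ultra-intense fields. \emph{J. Phys. B}, 29, 1996.

\bibitem{GJY} A. Galtbayar, A. Jensen, and K. Yajima. Local time-decay of solutions to Schr\"odinger equations with time-periodic potentials. \emph{J. Stat. Phys.}, 116, 2004.

\bibitem{Goldberg} M. Goldberg. Strichartz estimates for the Schr\"odinger equation with time-periodic $L^{n/2}$ potentials. \emph{J. Funct. Anal.}, 256, 2009.

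\bibitem{JauslinLebowitz} H. R. Jauslin and J. L. Lebowitz. Spectral and stability aspects of quantum chaos. \emph{Chaos}, 1, 1991.

\bibitem{KeelTao} M. Keel and T. Tao. Endpoint Strichartz estimates. \emph{Amer. J. Math.}, 120, 1998.

\bibitem{KirrWeinstein} E. Kirr and M. I. Weinstein. Parametrically excited Hamiltonian partial differential equations. \emph{SIAM J. Math. Anal.}, 33, 2001.

\bibitem{KusiakSylvester} S. Kusiak and J. Sylvester. The scattering support. \emph{Comm. Pure Appl. Math.}, 56, 2003.

\bibitem{MollerSkibsted} J. S. M{\o}ller and E. Skibsted. Spectral theory of time-periodic many-body systems. \emph{Adv. Math.}, 188, 2004.

\bibitem{Pillet} C.-A. Pillet. Asymptotic completeness for a quantum particle in a Markovian short range potential. \emph{Comm. Math. Phys.}, 105, 1986.

\bibitem{RRS} V. Rabinovich, S. Roch, and B. Silbermann. \emph{Limit Operators and Their Applications in Operator Theory}. Birkh\"auser, 2004.

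\bibitem{RodnianskiSchlag} I. Rodnianski and W. Schlag. Time decay for solutions of Schr\"odinger equations with rough and time-dependent potentials. \emph{Invent. Math.}, 155, 2004.

\bibitem{Sjostrand} J. Sj\"ostrand. Wiener type algebras of pseudodifferential operators. \emph{S\'eminaire \'Equations aux d\'eriv\'ees partielles}, \'Ecole Polytechnique, 1994--1995.

\bibitem{Skibsted} E. Skibsted. Finite energy subspace for time-periodic Schr\"odinger operators. arXiv:2602.05719.

\bibitem{SofferWeinstein} A. Soffer and M. I. Weinstein. Nonautonomous Hamiltonians. \emph{J. Stat. Phys.}, 93, 1998.

\bibitem{SylvesterUhlmann} J. Sylvester and G. Uhlmann. A global uniqueness theorem for an inverse boundary value problem. \emph{Ann. of Math.}, 125, 1987.

\bibitem{Titchmarsh} E. C. Titchmarsh. \emph{The Theory of Functions}. Oxford University Press, second edition, 1939.

\bibitem{Yajima} K. Yajima. Resonances for the AC-Stark effect. \emph{Comm. Math. Phys.}, 87, 1982.

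\end{thebibliography}

\end{document}
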